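\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Ad}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
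\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}

\title{Fibers of rank zero: the surfaces $y^2=x^3+Ax+t$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A non-isotrivial elliptic surface over $\Q$ is expected to have a positive proportion of fibers whose rank equals the generic rank. The examples in the literature with infinitely many such fibers rely on rational $2$-torsion, and the fibers they produce have density zero. We treat the surfaces $y^2=x^3+Ax+t$, which have neither torsion sections nor isogenies. Among the quadratic twists of any one of them, we prove that all but at most one have fibers of rank zero for a set of $t$ of positive upper density in $\frac1M\Z$, for some integer $M$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\cE$ be a non-constant elliptic curve over $\Q(t)$. Silverman \cite{Sil} showed that the rank of the fiber $\cE_t(\Q)$ is at least the rank of $\cE(\Q(t))$ for all but finitely many $t\in\Q$. Showing that equality holds for many $t$ is much harder, because one has to bound Selmer groups along a family with a single parameter.

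In this paper we do so, for a set of $t$ of positive upper density, on non-isotrivial surfaces whose monodromy is as large as possible.

\subsection{Fibers of minimal rank}
The expected behavior is as follows.

\begin{conj}[see \cite{CP,Zyw2}]\label{conj}
Let $\cE$ be a non-isotrivial elliptic curve over $\Q(t)$ of rank $r$. Then $\cE_t(\Q)$ has rank $r$ for infinitely many $t$, and indeed for a positive proportion of $t$.
\end{conj}

For $A\in\Q^\times$, let $\cE_A$ be the elliptic surface with fibers
\[
E_{A,t}\colon y^2=x^3+Ax+t.
\]
It is a non-isotrivial rational elliptic surface with singular fibers of types $\mathrm I_1$, $\mathrm I_1$ and $\mathrm{II}^*$. Its group of sections over $\overline\Q$ is trivial. Its monodromy group is $\SL_2(\Z)$, so it has no cyclic isogeny of degree greater than $1$, even over $\overline\Q(t)$. Up to rescaling $t$, the surface depends only on $A$ modulo fourth powers, and its quadratic twists over $\Q$ are the surfaces $\cE_{AD^2}$ with $D$ positive and squarefree.

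\subsection{Main results}
We measure density among the values of $t$ with a fixed denominator.

\begin{theorem}\label{thm:main}
Let $A\in\Q^\times$. For every positive squarefree integer $D$, with at most one exception, there is an integer $M\geq1$ such that
\[
\{n\in\Z : \Sel_2(E_{AD^2,\,n/M})=0\}
\]
has positive upper density. In particular, the corresponding fibers of $\cE_{AD^2}$ have rank zero, and they form a non-thin set.
\end{theorem}

For instance, the conclusion holds for at least one of $y^2=x^3+x+t$ and $y^2=x^3+4x+t$. Clearing denominators gives a statement about integers.

\begin{corollary}\label{cor:main}
Every class in $\Q^\times/\Q^{\times2}$ contains an integer $A$ with the following property: the integers $t$ for which $y^2=x^3+Ax+t$ has no solution in $\Q^2$ have positive upper density.
\end{corollary}

The same proof produces fibers of Selmer rank one, this time with no exception.

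\begin{theorem}\label{thm:one}
For every $A\in\Q^\times$ there is an integer $M\geq 1$ such that the integers $n$ with $E_{A,n/M}(\Q)[2]=0$ and $\Sel_2(E_{A,n/M})\cong\Z/2$ have positive lower density.
\end{theorem}

\begin{remark}
We expect that the exception in Theorem \ref{thm:main} never occurs, but our method cannot exclude it. It shows that one of any two twists has the stated property without saying which. For the same reason, we obtain upper rather than lower density. We make no claim about the density among all rational $t$ ordered by height.
\end{remark}

\begin{remark}
Converse theorems at the prime $2$ have recently been announced in rank zero \cite{BT,OAI} and in rank one \cite{OAI}. They imply that the fibers in Theorem \ref{thm:main} have analytic rank zero, and that those in Theorem \ref{thm:one} have algebraic and analytic rank one. We do not use them.
\end{remark}

\subsection{Related work}
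Positive proportions of curves of rank zero are known in many isotrivial families; see for example \cite{HB,Smi,ABS}. Bhargava--Shankar \cite{BS2} obtained a positive proportion in the two-parameter family of all elliptic curves.

For non-isotrivial surfaces, even the first assertion of Conjecture \ref{conj} had no unconditional example until recently. Caro--Pasten \cite{CP} proved it for the Legendre surface, assuming that there are infinitely many Mersenne primes. Melistas \cite{Mel} found surfaces with infinitely many fibers of rank at most $r+1$. Zywina \cite{Zyw1} gave the first unconditional example, and later \cite{Zyw2} further ones over all number fields. His proofs use descent along a $2$-isogeny, at values of $t$ for which the factors of the discriminant are essentially prime. Such values have density zero, and $\cE_A$ has no such isogeny.

Our proof has two sources. The first is the count of binary quartic forms by Bhargava--Shankar \cite{BS1}. Ruth \cite{Ruth} and Alp\"oge \cite{Alp} combined it with the circle method to treat the isotrivial family $A=0$, and \S\S\ref{s:local}--\ref{s:count} adapt their strategy to $A\neq0$. In the two-parameter family, averages of Selmer groups with modified local conditions were computed by Paterson \cite{Pat}. The second source is the comparison of Selmer groups of quadratic twists by Kramer \cite{Kra} and Mazur--Rubin \cite{MR}. The use of the twist by $-1$ to change parity within a family also appears in \cite{BS2}.

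\subsection{Idea of proof}
The expected average size of the $2$-Selmer group is $3$ \cite{PR}, and this number is just too large to yield rank zero. Even if the two parities are equidistributed, it allows half of the groups to have order $2$ and half to have order $4$. In the two-parameter family, one avoids the problem by passing to $3$-Selmer groups \cite{BS2}. With $A$ fixed, that would require counting points on a quartic hypersurface in ten variables.

We stay with $2$-descent and consider the four curves
\[
E_{A,t},\qquad E_{A,-t},\qquad E_{AD^2,D^3t},\qquad E_{AD^2,-D^3t}.
\]
They are quadratic twists of one another, so their Selmer groups lie in a common cohomology group, and they are fibers of only two surfaces. We choose congruence conditions on $t$ under which their local Selmer conditions differ at exactly two primes. The four curves then fall into two pairs, one of even and one of odd Selmer parity. We cannot tell which pair is even, and we do not need to.

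If the two Selmer groups in a pair meet trivially, global duality shows that their dimensions add up to at most $2$. In the even pair, one of them must then vanish. So it suffices to find many $t$ for which both intersections are trivial.

An intersection is cut out by stricter local conditions than a Selmer group, and its first moment is correspondingly smaller. We show that the two intersections together contain at most $3/4$ of a nonzero element on average. Hence both are trivial for at least a quarter of our values of $t$. Nonzero elements correspond to orbits of binary quartic forms on a fixed affine quadric in five variables, which is within reach of the circle method.

\subsection*{Outline}
In \S\ref{s:twists}, we compare the Selmer groups of four twists. In \S\ref{s:main}, we deduce the main results from two statements: the existence of suitable congruence conditions, and a bound for a first moment. The first is proved in \S\ref{s:conditions}. For the second, we construct test functions in \S\ref{s:local} and carry out the count in \S\ref{s:count}.

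\subsection*{Notation}
Dimensions of cohomology groups are taken over $\F_2$. We write $v_p$ for the valuation on $\Q_p$, and we normalize the Haar measure on $\Q_p$ by $\vol(\Z_p)=1$. The upper and lower densities of $\Sigma\subseteq\Z$ are the upper and lower limits of $\#(\Sigma\cap[-X,X])/2X$. Singular fibers are always omitted.

\section{Selmer groups of quadratic twists}\label{s:twists}
We recall the local conditions for $2$-descent in \S\ref{ss:kummer}. In \S\ref{ss:four}, we give a criterion for one of four twists to have trivial Selmer group.

\subsection{Kummer images}\label{ss:kummer}
Let $k$ be a field of characteristic $0$, let $g\in k[x]$ be a monic separable cubic, and let $\theta$ be the image of $x$ in $R\coloneqq k[x]/(g)$. For $\delta\in k^\times$, let $E^\delta$ be the elliptic curve $\delta y^2=g(x)$. If $g=x^3+Ax+t$, then $E^\delta\cong E_{\delta^2A,\delta^3t}$ via $(x,y)\mapsto(\delta x,\delta^2y)$.

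The curves $E^\delta$ all have the same $2$-torsion module $E[2]$, and
\[
H^1(k,E[2])=\ker\big(\Nm\colon R^\times/R^{\times2}\to k^\times/k^{\times2}\big).
\]
If $R$ is a field, this group maps isomorphically onto $R^\times/k^\times R^{\times2}$. If $R=k\times K$, it projects isomorphically onto $K^\times/K^{\times2}$.

The Kummer map sends $(x,y)\in E^\delta(k)$ to $\delta(x-\theta)$. For a point of order $2$, the vanishing component is instead determined by the norm condition. Let $L^\delta\subseteq H^1(k,E[2])$ be the image of the Kummer map. It depends only on $\delta$ modulo squares. We use the following standard facts.
\begin{enumerate}
\item[(L1)] For $k=\Q_p$ or $\R$, the subspace $L^\delta$ is its own annihilator under the local Tate pairing, and this pairing does not depend on $\delta$.
\item[(L2)] For $k=\Q_p$, we have $\#L^\delta=|2|_p^{-1}\cdot\#E[2](\Q_p)$.
\item[(L3)] Let $k=\Q_p$ with $p$ odd. If $E^\delta$ has good reduction, then $L^\delta$ is the unramified subgroup. If $g\in\Z_p[x]$ and $v_p(\disc g)\leq1$, then $L^\delta=L^1$ for all $\delta\in\Z_p^\times$ \cite[Lemma 2.10]{MR}.
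\item[(L4)] If $k=\R$ and $g$ has exactly one real root, then $H^1(\R,E[2])=0$.
\end{enumerate}

\begin{lemma}\label{lem:constant}
Let $k=\Q_p$. If $g'$ is a monic cubic sufficiently close to $g$, then matching each root of $g$ with the nearest root of $g'$ identifies the two $2$-torsion modules, and it identifies the subspaces $L^\delta$ for all $\delta\in\Q_p^\times$.
\end{lemma}
\begin{proof}
The matching is Galois-equivariant. By Krasner's lemma, the fiber of a finite \'etale torsor over a $\Q_p$-point varies in a locally constant way. The Kummer class of a point $P$ is the fiber of multiplication by $2$ over $P$, and $P$ deforms with $g$ by smoothness. So $L^\delta$ for $g$ is contained in $L^\delta$ for $g'$, and (L2) gives equality. Only finitely many $\delta$ need to be considered.
\end{proof}

\subsection{Four twists}\label{ss:four}
Now let $k=\Q$. For a place $v$, let $L_v^\delta$ be the Kummer image over $\Q_v$. Then
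\[
\Sel^\delta\coloneqq\Sel_2(E^\delta)=\{\xi\in H^1(\Q,E[2]) : \xi_v\in L_v^\delta\text{ for all }v\}.
\]
Put
\[
\dist_v(\delta,\delta')\coloneqq\dim L_v^\delta/(L_v^\delta\cap L_v^{\delta'}),\qquad \dist(\delta,\delta')\coloneqq\sum_v\dist_v(\delta,\delta').
\]
The sum is finite by (L3).

\begin{lemma}\label{lem:pair}
Let $\delta,\delta'\in\Q^\times$.
\begin{enumerate}
\item We have $\dim\Sel^\delta+\dim\Sel^{\delta'}\equiv\dist(\delta,\delta')\pmod2$.
\item If $\Sel^\delta\cap\Sel^{\delta'}=0$, then $\dim\Sel^\delta+\dim\Sel^{\delta'}\leq\dist(\delta,\delta')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is Kramer's congruence \cite{Kra}, in the form given by \cite[Theorem 2.7 and Lemma 2.9]{MR}. For part (2), consider
\[
Q\coloneqq\bigoplus_v\,(L_v^\delta+L_v^{\delta'})/(L_v^\delta\cap L_v^{\delta'}).
\]
By (L1), this space has dimension $2\dist(\delta,\delta')$, and the sum of the local Tate pairings is a nondegenerate pairing on it. The kernel of the localization map $\Sel^\delta+\Sel^{\delta'}\to Q$ is $\Sel^\delta\cap\Sel^{\delta'}=0$. By global reciprocity, the image is contained in its own annihilator, so its dimension is at most $\frac12\dim Q$.
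\end{proof}

\begin{prop}\label{prop:four}
Let $\alpha,\beta\in\Q^\times$ satisfy
\[
\dist(1,\alpha)=\dist(\beta,\alpha\beta)=2\quad\text{and}\quad\dist(1,\beta)=1.
\]
Suppose that $\Sel^1\cap\Sel^\alpha=\Sel^\beta\cap\Sel^{\alpha\beta}=0$. Then one of the pairs $(\Sel^1,\Sel^\alpha)$ and $(\Sel^\beta,\Sel^{\alpha\beta})$ contains the zero group, and the other consists of two groups of order $2$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:pair}(1), both dimensions are even in one pair and both are odd in the other. By Lemma \ref{lem:pair}(2), the dimensions in each pair add up to at most $2$.
\end{proof}

\section{Proofs of the main results}\label{s:main}
In \S\ref{ss:data} and \S\ref{ss:moment}, we state the two results that supply the hypotheses of Proposition \ref{prop:four}. Their proofs occupy the rest of the paper. In \S\ref{ss:proofs}, we deduce the main results from them.

Outside \S\ref{ss:proofs}, we fix a nonzero integer $A$ and put
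\[
g_t\coloneqq x^3+Ax+t,\qquad\Delta(t)\coloneqq4A^3+27t^2.
\]
The objects of \S\ref{s:twists} attached to $g_t$ are now functions of $t$.

\subsection{Local data}\label{ss:data}
Let $\alpha,\beta$ be nonzero integers. For $t\in\Q_p$ with $\Delta(t)\neq0$, put
\[
\Omega_p(t)\coloneqq(L_p^1\cap L_p^\alpha)\cup(L_p^\beta\cap L_p^{\alpha\beta}),\qquad m_p(t)\coloneqq\frac{\#\Omega_p(t)}{\#L_p^1}.
\]

\begin{definition}
A \emph{local datum} for $(\alpha,\beta)$ consists of a finite set $S$ of primes, containing those that divide $6A\alpha\beta$, and nonempty compact open sets $U_p\subseteq\Q_p$ for $p\in S$, such that
\begin{itemize}
\item $\Delta$ does not vanish on $U_p$,
\item $m_p$ and all the functions $\dist_p(\delta,\delta')$ are constant on $U_p$,
\item $g_t$ is irreducible over $\Q_2$ for all $t\in U_2$.
\end{itemize}
\end{definition}

\begin{prop}\label{prop:datum}
Let $D>1$ be squarefree, and let $\Lambda$ be the subgroup $\{\pm1,\pm D\}$ of $\Q^\times/\Q^{\times2}$. There are generators $\alpha,\beta\in\{-1,D,-D\}$ of $\Lambda$ and a local datum for $(\alpha,\beta)$ such that
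\[
\sum_{p\in S}\dist_p(1,\alpha)=\sum_{p\in S}\dist_p(\beta,\alpha\beta)=2,\qquad\sum_{p\in S}\dist_p(1,\beta)=1,\qquad\prod_{p\in S}m_p\leq\frac38.
\]
If $D=5$, we can take $\beta=-1$.
\end{prop}

\subsection{A first moment}\label{ss:moment}
Fix a local datum for $(\alpha,\beta)$. For $p\notin S$, put
\[
U_p\coloneqq\{t\in\Z_p : v_p(\Delta(t))\leq1\}.
\]
For $t$ in this set, (L3) shows that $L_p^1=L_p^\alpha=L_p^\beta=L_p^{\alpha\beta}$. Hence $\Omega_p(t)=L_p^1$ and $m_p=1$.

Let $\cT(X)$ be the set of rational numbers in $(X,2X]$ that lie in $U_p$ for every prime $p$. For such $t$, let $N(t)$ be the number of nonzero elements of
\[
(\Sel^1\cap\Sel^\alpha)\cup(\Sel^\beta\cap\Sel^{\alpha\beta}).
\]

\begin{theorem}\label{thm:moment}
The product $\mu\coloneqq\prod_p\vol(U_p)$ is positive, $\#\cT(X)\sim\mu X$, and
\[
\limsup_{X\to\infty}\frac1X\sum_{t\in\cT(X)}N(t)\leq2\mu\prod_{p\in S}m_p.
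\]
\end{theorem}

\subsection{Deduction of the main results}\label{ss:proofs}
For $u\in\Q^\times$ we have $E_{A,t}\cong E_{u^4A,u^6t}$. So the properties asserted in Theorems \ref{thm:main} and \ref{thm:one} are unchanged, apart from the value of $M$, when the coefficient of $x$ is multiplied by a fourth power.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $D_1\neq D_2$ are both exceptions. Replace $A$ by an integer in the class of $AD_1^2$ modulo fourth powers, and let $D>1$ be the squarefree part of $D_1D_2$. The conclusion then fails for both $\cE_A$ and $\cE_{AD^2}$.

Take the local datum of Proposition \ref{prop:datum}. As the sets $U_p$ are compact, there is an $M$ such that $\cT(X)\subseteq\frac1M\Z$ for all $X$. Theorem \ref{thm:moment} gives $\sum_{t\in\cT(X)}N(t)\leq(\frac34\mu+o(1))X$, and therefore
\begin{equation}\label{eq:many}
\#\{t\in\cT(X) : N(t)=0\}\geq\big(\tfrac14\mu-o(1)\big)X.
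\end{equation}
For large $X$ and $t\in\cT(X)$, the cubic $g_t$ has exactly one real root. By (L3) and (L4), only the primes in $S$ contribute to the distances between elements of $\Lambda$. So Proposition \ref{prop:four} applies to every $t$ counted in \eqref{eq:many}, and one of the curves
\[
E_{A,t},\qquad E_{A,-t},\qquad E_{AD^2,D^3t},\qquad E_{AD^2,-D^3t}
\]
has trivial $2$-Selmer group. At least one of these four alternatives occurs for a set of $t$ of positive upper density in $\frac1M\Z$. This is a contradiction.

The last assertion holds because a thin subset of $\Q$ meets $\frac1M\Z$ in a set of density zero \cite[\S3.4]{Ser}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Theorem \ref{thm:main}, the given class contains an integer $A_0$ such that $E_{A_0,n/M}$ has rank zero for a set of $n$ of positive upper density. Put $A=M^4A_0$, so that $E_{A_0,n/M}\cong E_{A,M^5n}$. Since $\cE_A$ has no nonzero torsion section, the values of $t$ for which $E_{A,t}(\Q)$ has a point of order $2$, $3$, $5$ or $7$ form a thin set. By Mazur's theorem \cite{Maz}, all other fibers of rank zero have trivial Mordell--Weil group.
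\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
We may assume that $A$ is an integer. Take the local datum of Proposition \ref{prop:datum} with $D=5$ and $\beta=-1$. As above, \eqref{eq:many} holds, and Proposition \ref{prop:four} applies to each $t$ counted there. So one of $E_{A,t}$ and $E_{A,-t}$ has $2$-Selmer group of order $2$. Neither has a rational point of order $2$, since $t\in U_2$.
\end{proof}

\section{Local conditions}\label{s:conditions}
This section proves Proposition \ref{prop:datum}. Near $t=\infty$, the fibers of $\cE_A$ approximate curves with $j$-invariant $0$, whose Kummer images we compute in \S\ref{ss:pure}. These suffice unless $D=3$. For that case we use two further fibers, described in \S\ref{ss:other}.

Let $\psi$ be a quadratic character of a subgroup of $\Q_p^\times$. We say that the $L^\delta$ \emph{follow $\psi$} if, for $\delta,\delta'$ in this subgroup, they are lines and
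\[
L^\delta=L^{\delta'}\iff\psi(\delta)=\psi(\delta').
\]

\subsection{Pure cubics}\label{ss:pure}
Let $\psi_3$ be the quadratic character of $\Q_3^\times$ whose kernel is generated by $-3$ and the squares. Note that $\psi_3(-1)=-1$.

\begin{lemma}\label{lem:pure}
Let $k=\Q_p$.
\begin{enumerate}
\item If $p$ is odd and $g=x^3-p$, then every $L^\delta$ is zero.
\item If $p=2$ and $g=x^3-2$, then the $L^\delta$ follow $\delta\mapsto(-1)^{v_2(\delta)}$.
\item If $p=3$ and $g=x^3-1$, then the $L^\delta$ follow $\psi_3$.
\item If $p\equiv1\pmod3$ and $g=x^3-p^3$, then every $L^\delta$ has dimension $2$. If $\delta,\delta'$ are units and $\delta/\delta'$ is not a square, then $L^\delta\cap L^{\delta'}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The dimensions are given by (L2), and this proves (1).

(2) The field $R$ is totally ramified, with ring of integers $\Z_2[\theta]$ and $\theta^3=2$. We work in $R^\times/\Q_2^\times R^{\times2}$. A unit congruent to $1$ modulo $4\theta$ is a square, so a unit congruent to $1$ modulo $4$ is a square or $5$ times a square. Hence the class of a unit depends only on its residue modulo $4$.

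A unit with trivial class has the form $cw^2$, where $c\in\Z_2^\times$ and $w=w_0+w_1\theta+w_2\theta^2$ with $w_i\in\Z_2$ and $w_0$ odd. We have
\[
w^2=(w_0^2+4w_1w_2)+2(w_0w_1+w_2^2)\theta+(w_1^2+2w_0w_2)\theta^2.
\]
The coefficient of $\theta$ is even. If the coefficient of $\theta^2$ is divisible by $4$, then $w_1$ and $w_2$ are even, and the coefficient of $\theta$ is divisible by $4$. Therefore $1+\theta$, $1+2\theta$ and their product all have nontrivial class. Taking $w=1+\theta+\theta^2$ gives $w^2\equiv1-\theta^2\pmod4$, so $1+\theta$ and $1-\theta$ have the same class.

A point of $E^\delta$ with first coordinate $x\neq0$ has the class of $1-\theta/x$. For $x\in\Z_2^\times$ we have $g(x)\equiv x-2\pmod8$, so $g(x)$ runs over all square classes of even valuation, and $1-\theta/x\equiv1\pm\theta\pmod4$. For $v_2(x)=-1$ we have $g(x)\in x\Q_2^{\times2}$, so $g(x)$ runs over all square classes of odd valuation, and $1-\theta/x\equiv1+2\theta\pmod4$. Thus $L^\delta$ is spanned by $1+\theta$ when $v_2(\delta)$ is even, and by $1+2\theta$ when $v_2(\delta)$ is odd.

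(3) Here $R=\Q_3\times K$, where $K=\Q_3(\zeta_3)$ is ramified. The point $(1,0)$ maps to $\delta(1-\zeta_3)\in K^\times/K^{\times2}$. This element has odd valuation, so it spans $L^\delta$. Finally, $\delta/\delta'$ is a square in $K$ exactly when $\psi_3(\delta/\delta')=1$.

(4) The roots $\theta_1,\theta_2,\theta_3$ lie in $\Q_p$, and their differences have valuation $1$. Let $\delta$ be a unit. For $j\neq i$, the $j$-th component of the image of $(\theta_i,0)$ is $\delta(\theta_i-\theta_j)$, which has odd valuation. The $i$-th component has even valuation. So these three images are the nonzero elements of $L^\delta$, and they are distinguished by their valuations. A nonzero element of $L^\delta\cap L^{\delta'}$ would thus come from the same $(\theta_i,0)$ on both curves. Comparing $j$-th components shows that $\delta/\delta'$ would be a square.
\end{proof}

\subsection{Two further fibers}\label{ss:other}
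\begin{lemma}\label{lem:other}\hfill
\begin{enumerate}
\item Let $p\nmid6A$ be a prime modulo which $-3A$ is a square. There is a $t\in\Z_p$ with $\Delta(t)\neq0$ for which the $L_p^\delta$ follow the Legendre symbol on $\Z_p^\times$.
\item Suppose that $A=m^2$ with $m\in\Z$. For $t=0$, the $L_3^\delta$ follow $\delta\mapsto(-1)^{v_3(\delta)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both parts we will have $R=\Q_p\times K$, with $K$ the unramified quadratic extension. Then each $L^\delta$ is a line in $K^\times/K^{\times2}$. A unit of $K$ is a square exactly when its norm is a square in $\Q_p$. In particular, all elements of $\Z_p^\times$ are squares in $K$.

(1) Let $u\in\Z_p^\times$ be a nonsquare. By Hensel's lemma there is an $r\in\Z_p^\times$ with $-3r^2-p^2u=A$. Then
\[
(x+2r)\big((x-r)^2-p^2u\big)=g_t(x)\quad\text{for }t=2r(r^2-p^2u).
\]
For $z\in\Z_p$, the value $g_t(r+pz)$ lies in the square class of $3r(z^2-u)$. The unit $z^2-u$ takes values in both square classes, because $\sum_{z\in\F_p}\big(\frac{z^2-u}p\big)=-1$. So for each unit $\delta$ there is a point of $E^\delta$ with first coordinate $r+pz$, where $z^2-u$ lies in the square class of $3r\delta$. Its image is $\delta p(z-\sqrt u)$, which has odd valuation and hence spans $L^\delta$. The unit $\delta(z-\sqrt u)$ is a square in $K$ exactly when $3r\delta$ is a square in $\Q_p$.

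(2) If $v_3(m\delta)$ is even, then $E^\delta$ has good reduction, and $L^\delta$ consists of the classes of even valuation. If $v_3(m\delta)$ is odd, then $(0,0)$ maps to $-m\delta\sqrt{-1}$. This has odd valuation, and its class is the same for all such $\delta$.
\end{proof}

\subsection{Choice of the local datum}
\begin{proof}[Proof of Proposition \ref{prop:datum}]
For $t=cp^{-6j}$, rescaling $x$ and $y$ turns $\delta y^2=g_t(x)$ into $\delta y^2=x^3+Ap^{4j}x+c$. For large $j$, this cubic is close to $x^3+c$. By Lemma \ref{lem:constant}, each behavior described in Lemma \ref{lem:pure} therefore occurs for all $t$ in some nonempty compact open subset of $\Q_p$ on which $\Delta\neq0$. The same is true of Lemma \ref{lem:other}. We take these sets small enough that $m_p$ and the distances are constant on them.

We always choose $U_2$ as in Lemma \ref{lem:pure}(2), so $g_t$ is irreducible over $\Q_2$. When $D$ is odd, the spaces $L_2^\delta$ for $\delta\in\Lambda$ then coincide. In each case below we name two primes. We let $S$ consist of these and the primes dividing $6AD$. At the remaining odd primes of $S$ we use Lemma \ref{lem:pure}(1). Thus, away from the two named primes, $m_p=1$ and all distances between elements of $\Lambda$ vanish.

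\emph{Case 1: $D$ is odd and $D\neq3$.} Since $\sqrt D\notin\Q(\zeta_{12})$, there is a prime $\ell\equiv1\pmod{12}$ with $\big(\frac D\ell\big)=-1$. Use Lemma \ref{lem:pure}(3) at $3$ and Lemma \ref{lem:pure}(4) at $\ell$. Put $\beta=-1$, and choose $\alpha=\pm D$ with $\psi_3(\alpha)=1$.

At $3$, we have two distinct lines $L^1=L^\alpha$ and $L^\beta=L^{\alpha\beta}$, so $m_3=3/2$. At $\ell$, we have two planes $L^1=L^\beta$ and $L^\alpha=L^{\alpha\beta}$ that meet trivially, so $m_\ell=1/4$. The distances are as required, and $m_3m_\ell=3/8$.

\emph{Case 2: $D$ is even or $D=3$.} We find primes $\ell_1,\ell_2$ at which the $L^\delta$ follow characters whose pullbacks $\chi_1,\chi_2$ to $\Lambda$ are distinct and nontrivial.
\begin{itemize}
\item If $D$ is even, use Lemma \ref{lem:pure}(2) at $\ell_1=2$ and Lemma \ref{lem:pure}(3) at $\ell_2=3$. Then $\chi_1(D)=-1$, $\chi_1(-1)=1$ and $\chi_2(-1)=-1$.
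\item If $D=3$ and $A$ is not a square, choose $\ell_2\nmid6A$ modulo which neither $-3$ nor $A$ is a square. Use Lemma \ref{lem:pure}(3) at $\ell_1=3$ and Lemma \ref{lem:other}(1) at $\ell_2$. Then $\chi_1(-1)=-1$, $\chi_1(-3)=1$ and $\chi_2(-3)=-1$.
\item If $D=3$ and $A$ is a square, choose $\ell_2\equiv7\pmod{12}$ not dividing $A$. Use Lemma \ref{lem:other}(2) at $\ell_1=3$ and Lemma \ref{lem:other}(1) at $\ell_2$. Then $\chi_1(3)=-1$, $\chi_1(-1)=1$ and $\chi_2(-1)=-1$.
\end{itemize}
Now $(\chi_1,\chi_2)\colon\Lambda\to\{\pm1\}^2$ is an isomorphism. Let $\alpha$ and $\beta$ be the preimages of $(-1,-1)$ and $(-1,1)$. The distances are as required. Both $\Omega_{\ell_1}$ and $\Omega_{\ell_2}$ are zero, so $m_{\ell_1}m_{\ell_2}=1/4$.
\end{proof}

\section{Test functions and local integrals}\label{s:local}
We now turn to Theorem \ref{thm:moment}. In \S\ref{ss:orbits}, we recall how Selmer classes give orbits of binary quartic forms. In \S\ref{ss:measures}--\S\ref{ss:real}, we construct functions whose orbital integrals detect our local conditions, and we compute their masses.

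\subsection{Binary quartic forms}\label{ss:orbits}
Let $V$ be the space of forms
\[
f=ax^4+bx^3y+cx^2y^2+dxy^3+ey^4.
\]
The group $G\coloneqq\PGL_2$ acts on $V$ by $(h\cdot f)(x,y)=\det(h)^{-2}f((x,y)h)$, with invariants
\[
\sA(f)\coloneqq-\tfrac13(12ae-3bd+c^2),\qquad \sT(f)\coloneqq-\tfrac1{27}(72ace+9bcd-27ad^2-27b^2e-2c^3).
\]
Let $V^{\mathrm{reg}}$ be the open set where $4\sA^3+27\sT^2\neq0$. Let $V_A$ be the quadric $\sA=A$, and let $V_{A,t}\subseteq V_A$ be the locus $\sT=t$. The latter contains
\[
\kappa(A,t)\coloneqq x^3y+Axy^3+ty^4.
\]
The following parametrization goes back to Birch--Swinnerton-Dyer \cite{BSD}. See \cite[\S3.1]{BS1}, and \cite{BG} for the cohomological formulation.

\begin{prop}\label{prop:orbits}
Let $k$ be a field of characteristic $0$, and let $A,t\in k$ satisfy $4A^3+27t^2\neq0$.
\begin{enumerate}
\item The variety $V_{A,t}$ is a single geometric orbit. The stabilizer of $\kappa(A,t)$ is $E_{A,t}[2]$, acting on the $x$-line through translations of the curve. Hence the $G(k)$-orbits on $V_{A,t}(k)$ correspond to the elements of
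\[
\ker\big(H^1(k,E_{A,t}[2])\to H^1(k,G)\big),
\]
and all stabilizers in $G(k)$ are isomorphic to $E_{A,t}[2](k)$.
\item The zero class corresponds to the forms with a linear factor over $k$.
\item The Kummer class of $(x_0,y_0)\in E_{A,t}(k)$ corresponds to the orbit of
\[
\tfrac14\big(x^4-6x_0x^2y^2+8y_0xy^3-(3x_0^2+4A)y^4\big).
\]
\end{enumerate}
\end{prop}

\begin{corollary}\label{cor:orbits}
Assume that $\Delta(t)\neq0$.
\begin{enumerate}
\item For $t\in k$ and $\delta\in k^\times$, each class in $L^\delta$ corresponds to an orbit on $V_{A,t}(k)$.
\item For $t\in\Q$ and $\delta\in\Q^\times$, each nonzero class in $\Sel^\delta$ corresponds to an orbit on $V_{A,t}(\Q)$ consisting of forms with no rational linear factor.
\item For $p$ odd and $t\in\Z_p$, the orbit of each class in $L_p^1$ meets $V(\Z_p)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Multiplication by $\delta$ is a $G$-equivariant isomorphism $V_{A,t}\to V_{\delta^2A,\delta^3t}$, and $\diag(1,\delta)$ carries $\delta\kappa(A,t)$ to $\kappa(\delta^2A,\delta^3t)$. The resulting isomorphism of stabilizers is the identification of $2$-torsion modules from \S\ref{ss:kummer}. So (1) follows from Proposition \ref{prop:orbits}(3) for $E_{\delta^2A,\delta^3t}$.

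Part (2) follows from (1), Proposition \ref{prop:orbits}(2), and the Hasse principle for $H^1(\Q,\PGL_2)$.

For (3), points with integral coordinates are covered by Proposition \ref{prop:orbits}(3). The other points lie in the formal group, which is $2$-divisible. Their class is zero and is represented by $\kappa(A,t)$.
\end{proof}

\subsection{Measures}\label{ss:measures}
Let $\omega$ generate the invariant top forms on $G$ over $\Z$. We give $G(\R)$ the measure $dh=|\omega|_\infty$. We give $G(\Q_p)$ the measure $dh=(1-p^{-2})^{-1}|\omega|_p$, for which $G(\Z_p)$ has volume $1$. The group $G$ has class number $1$ and Tamagawa number $2$, so
\begin{equation}\label{eq:tamagawa}
G(\Q)\backslash G(\Ad)/G(\widehat\Z)=G(\Z)\backslash G(\R),\qquad\vol\big(G(\Z)\backslash G(\R)\big)=2\zeta(2).
\end{equation}

For a place $v$ and a function $\Phi$, define the orbital integral
\[
O(\Phi,f)\coloneqq\int_{G(\Q_v)}\Phi(h^{-1}\cdot f)\,dh.
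\]
The map $(h,A',t)\mapsto h\cdot\kappa(A',t)$ is a finite \'etale torsor over $V^{\mathrm{reg}}$, so $G(\Q_v)$ acts properly on $V^{\mathrm{reg}}(\Q_v)$. If $\Phi$ has compact support in $V^{\mathrm{reg}}(\Q_v)$, it follows that $O(\Phi,\cdot)$ is continuous when $\Phi$ is, and locally constant when $\Phi$ is. The same holds on $V_A\cap V^{\mathrm{reg}}$.

Let $df$ be the standard top form on $V$. Let $\eta\coloneqq df/d\sA$ be the Gelfand--Leray form on the smooth locus of a level set of $\sA$. Both forms are $G$-invariant.

\begin{lemma}\label{lem:jacobian}
Let $A'\in\Q_v$, and let $\Phi$ be continuous with compact support in $(V_{A'}\cap V^{\mathrm{reg}})(\Q_v)$. Put $\gamma_\infty=3$ and $\gamma_p=|3|_p(1-p^{-2})$. Then
\[
\int_{V_{A'}(\Q_v)}\Phi\,|\eta|_v=\gamma_v\int_{\Q_v}\frac1{\#E_{A',t}[2](\Q_v)}\sum_{f\in G(\Q_v)\backslash V_{A',t}(\Q_v)}O(\Phi,f)\,dt.
\]
\end{lemma}
\begin{proof}
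A $\Z$-basis of the Lie algebra of $G$ acts on $V$ by $x\partial_y$, $x\partial_x-2$ and $y\partial_x$. These operators send $\kappa(A',t)$ to
\[
x^4+3A'x^2y^2+4txy^3,\qquad x^3y-A'xy^3-2ty^4,\qquad3x^2y^2+A'y^4.
\]
Together with the partial derivatives $xy^3$ and $y^4$ of $\kappa$, they form a triangular matrix of determinant $3$. So $(h,A',t)\mapsto h\cdot\kappa(A',t)$ pulls $df$ back to $\pm3\,\omega\wedge dA'\wedge dt$.

Thus the form $\eta/d\sT$ on $V_{A',t}$ pulls back to $\pm3\omega$ under the orbit map at $\kappa(A',t)$. As $\omega$ is bi-invariant and $V_{A',t}$ is a single geometric orbit, the same holds at every base point. Each orbit map on $\Q_v$-points has fibers of size $\#E_{A',t}[2](\Q_v)$, and the formula follows from Fubini's theorem.
\end{proof}

\subsection{Nonarchimedean test functions}
Fix a local datum, and recall that $U_p$ and $m_p$ are then defined for all primes $p$.

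\begin{lemma}\label{lem:padic}
For each prime $p$, there is a nonnegative, locally constant, compactly supported, $G(\Z_p)$-invariant function $\Phi_p$ on $V_A(\Q_p)$ such that
\begin{enumerate}
\item $O(\Phi_p,f)=1$ whenever $\sT(f)\in U_p$ and the class of $f$ lies in $\Omega_p(\sT(f))$,
\item $\int\Phi_p\,|\eta|_p=|3/2|_p\,(1-p^{-2})\,m_p\vol(U_p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be the $G(\Q_p)$-stable set of forms described in (1). The class of $f$ is the fiber over $f$ of the finite \'etale torsor in \S\ref{ss:measures}, so it is locally constant. By Lemma \ref{lem:constant}, so is $\Omega_p(t)$. Hence $W$ is open in $V_A(\Q_p)$.

Given $t_0\in U_p$, take a compact open neighborhood in $W$ of a set of representatives for the finitely many orbits in $W$ above $t_0$. Since $\sT$ is a submersion on $W$, this neighborhood meets every orbit in $W$ above every $t$ near $t_0$. As $U_p$ is compact, some compact open set $C\subseteq W$ meets all orbits in $W$. We may take $C$ to be $G(\Z_p)$-stable.

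Put $\Phi_p=1/O(1_C,\cdot)$ on $C$, and $\Phi_p=0$ elsewhere. Then $O(\Phi_p,\cdot)=1_W$, which proves (1). By Corollary \ref{cor:orbits}(1), there are exactly $\#\Omega_p(t)$ orbits in $W$ above $t\in U_p$. So (2) follows from Lemma \ref{lem:jacobian} and (L2).
\end{proof}

\subsection{The archimedean test function}\label{ss:real}
Let $w\geq1_{[1,2]}$ be a continuous function on $\R$ supported in $[\frac12,3]$.

\begin{lemma}\label{lem:real}
There is a nonnegative continuous function $\phi$ with compact support in $V^{\mathrm{reg}}(\R)$ such that
\begin{enumerate}
\item $O(\phi,f)=w(\sT(f))$ whenever $|\sA(f)|\leq\frac14$,
\item $\int_{V_0(\R)}\phi\,|\eta|_\infty=\frac32\int_\R w(t)\,dt$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $(A',t)\in B\coloneqq[-\frac12,\frac12]\times[\frac12,3]$, we have $4A'^3+27t^2>0$. By (L4), the set $V_{A',t}(\R)$ is then a single orbit, with stabilizer of order $2$.

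Choose a nonnegative $\phi_0\in C_c(V^{\mathrm{reg}}(\R))$ that is positive on $\kappa(B)$. Choose a continuous $w_0\geq0$ that is supported in $[-\frac12,\frac12]$ and equals $1$ on $[-\frac14,\frac14]$. Put
\[
\phi(f)\coloneqq w_0(\sA(f))\,w(\sT(f))\,\frac{\phi_0(f)}{O(\phi_0,f)}
\]
above $B$, and $\phi=0$ elsewhere. Then (1) is clear, and (2) follows from Lemma \ref{lem:jacobian}.
\end{proof}

\section{Counting points on the quadric}\label{s:count}
We need two estimates for the number of points on $V_A$: an asymptotic formula in dilates of a fixed region (\S\ref{ss:circle}), and an upper bound that is uniform in the cusp (\S\ref{ss:cusp}). We combine them in \S\ref{ss:end} to prove Theorem \ref{thm:moment}.

\subsection{Dilates of a fixed region}\label{ss:circle}
We use the following case of Birch's theorem \cite{Bir}; for inhomogeneous polynomials, see \cite[Theorem 2.15]{vI}. Let $P\in\Z[x_1,\dots,x_5]$ have degree $2$ and nondegenerate quadratic part $P_2$, and let $\mathcal B\subseteq\R^5$ be a box. Then the number of integral zeros of $P$ in $H\mathcal B$ is
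\[
\Big(\sigma_\infty\prod_p\sigma_p+o(1)\Big)H^3\qquad\text{as }H\to\infty.
\]
Here $\sigma_\infty$ is the Gelfand--Leray measure of $\{P_2=0\}\cap\mathcal B$, and $\sigma_p$ is the density of zeros of $P$ in $\Z_p^5$.

\begin{lemma}\label{lem:circle}
For each $p$, let $\Psi_p$ be a locally constant, compactly supported function on $V_A(\Q_p)$, equal to the indicator function of $V(\Z_p)$ for almost all $p$. Let $\varphi$ be continuous with compact support in $V(\R)\smallsetminus\{0\}$. Then
\[
\lim_{H\to\infty}\frac1{H^3}\sum_{f\in V_A(\Q)}\varphi(f/H)\prod_p\Psi_p(f)=\int_{V_0(\R)}\varphi\,|\eta|_\infty\cdot\prod_p\int_{V_A(\Q_p)}\Psi_p\,|\eta|_p.
\]
\end{lemma}
\begin{proof}
By linearity, we may assume that $\prod_p\Psi_p$ is the indicator function of $f_0+qV(\widehat\Z)$, with $f_0\in V(\Q)$ and $q\in\Q^\times$. Apply the theorem to $P(x)=n(\sA(f_0+qx)-A)$, where $n$ clears denominators, and approximate $\varphi$ from above and below by step functions. Since $V_A$ is smooth, $\sigma_p$ is the integral of $|dx/dP|_p$. The form $dx/dP$ is a rational multiple of $\eta$, and this multiple disappears by the product formula.
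\end{proof}

\subsection{The cusp}\label{ss:cusp}
\begin{lemma}\label{lem:cusp}
Let $I$ be a nonzero integer, and let $H,s\geq1$. The number of integral solutions of $12ae-3bd+c^2=I$ with
\[
0<|a|\leq Hs^{-4},\quad|b|\leq Hs^{-2},\quad|c|\leq H,\quad|d|\leq Hs^2,\quad|e|\leq Hs^4
\]
is $O_I(H^3)$, uniformly in $s$.
\end{lemma}
\begin{proof}
Let $\rho(q)$ be the number of square roots of $I$ modulo $q$. This function is multiplicative. On powers of $p$ it is at most $2$ if $p\nmid2I$, and it is bounded otherwise. Hence $\rho(q)\ll_Iq^{1/2}$.

First suppose that $b=0$. Then $a$ divides $c^2-I$, and $e$ is determined by $a$ and $c$. The number of solutions is
\[
\ll Hs^2\sum_{1\leq a\leq Hs^{-4}}\frac{H\rho(a)}a\ll H^{5/2}.
\]

Now fix $a,b\neq0$, and put $q=\gcd(12a,3b)\leq12H$. As $q$ divides $c^2-I$, there are $O(H\rho(q)/q)$ choices of $c$. For each of them, the pairs $(d,e)$ lie in an arithmetic progression with step $(12a/q,3b/q)$. Their number is
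\[
\ll1+\min\Big(\frac{qHs^2}{|a|},\frac{qHs^4}{|b|}\Big)\ll\frac{qHs^3}{|ab|^{1/2}},
\]
because both entries of the minimum are at least $1$. So $(a,b)$ contributes $O(H^2s^3\rho(q)|ab|^{-1/2})$ solutions. For fixed $q$,
\[
\sum_{\substack{0<|a|\leq Hs^{-4}\\ q\mid12a}}|a|^{-1/2}\ll\frac{H^{1/2}}{qs^2},\qquad\sum_{\substack{0<|b|\leq Hs^{-2}\\ q\mid3b}}|b|^{-1/2}\ll\frac{H^{1/2}}{qs}.
\]
The total is therefore $\ll H^3\sum_q\rho(q)q^{-2}\ll H^3$.
\end{proof}

\subsection{The first moment}\label{ss:end}
\begin{proof}[Proof of Theorem \ref{thm:moment}]
\emph{Step 1: the size of $\cT(X)$.} This is the classical sieve for squarefree values of a quadratic polynomial \cite{Est}. For $p\notin S$, the polynomial $\Delta$ has at most two roots modulo $p^2$. So $\vol(U_p)\geq1-2p^{-2}$, and $\mu>0$.

Choose a product $M$ of powers of primes in $S$ such that $U_p\subseteq\frac1M\Z_p$ for all $p$. Let $z>\max S$. By the Chinese remainder theorem, the number of $t=n/M\in(X,2X]$ that lie in $U_p$ for all $p\leq z$ is asymptotic to $X\prod_{p\leq z}\vol(U_p)$. If such a $t$ is not in $\cT(X)$, then
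\[
27n^2+4A^3M^2=jp^2
\]
for some prime $p>z$ and some integer $j$, which is positive for large $X$. The primes $p\leq X$ account for $O(X/z+X/\log X)$ values of $n$. If $p>X$, then $j=O(1)$, and for each $j$ this Pell equation in $(n,p)$ has $O(\log X)$ solutions in our range. Letting $X\to\infty$ and then $z\to\infty$ gives $\#\cT(X)\sim\mu X$.

\emph{Step 2: unfolding.} Again fix $z>\max S$, and put $H=X^{1/3}$. For $p\leq z$, let $\Psi_p$ be the function $\Phi_p$ of Lemma \ref{lem:padic}. For $p>z$, let $\Psi_p$ be the indicator function of $V_A(\Z_p)$. Let $\Psi_\infty(f)=\phi(f/H)$, with $\phi$ as in Lemma \ref{lem:real}. Let $V_A(\Q)'$ be the set of forms in $V_A(\Q)$ with no rational linear factor.

Let $t\in\cT(X)$, and let $\xi$ be a class counted by $N(t)$. By Corollary \ref{cor:orbits}(2), it corresponds to the orbit of some $f_\xi\in V_A(\Q)'$, and distinct pairs $(t,\xi)$ give distinct orbits. The stabilizer of $f_\xi$ in $G(\Q)$ is trivial, because $g_t$ is irreducible over $\Q_2$.

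We have $\xi_p\in\Omega_p(t)$ for all $p$. It follows that $O(\Psi_v,f_\xi)\geq1$ at every place, provided that $H^2\geq4|A|$. For $p\leq z$ this is Lemma \ref{lem:padic}(1), for $p>z$ it follows from Corollary \ref{cor:orbits}(3), and for $v=\infty$ it is Lemma \ref{lem:real}(1). With $\Psi=\prod_v\Psi_v$, we get
\[
1\leq\int_{G(\Ad)}\Psi(h^{-1}\cdot f_\xi)\,dh=\int_{G(\Q)\backslash G(\Ad)}\sum_{f\in G(\Q)\cdot f_\xi}\Psi(h^{-1}\cdot f)\,dh.
\]
Sum over $(t,\xi)$. Since $\Psi$ is nonnegative and $G(\widehat\Z)$-invariant, \eqref{eq:tamagawa} gives
\begin{equation}\label{eq:unfold}
\frac1X\sum_{t\in\cT(X)}N(t)\leq\int_{G(\Z)\backslash G(\R)}F_H(h)\,dh,
\end{equation}
where
\[
F_H(h)\coloneqq\frac1{H^3}\sum_{f\in V_A(\Q)'}\phi(h^{-1}\cdot f/H)\prod_p\Psi_p(f).
\]

\emph{Step 3: a uniform bound.} By reduction theory, every class in $G(\Z)\backslash G(\R)$ has a representative $\diag(s^{-1},s)h_0$, with $s\geq1$ and $h_0$ in a fixed compact set. The function $\prod_p\Psi_p$ is bounded, and it is supported in $\frac1nV(\widehat\Z)$ for some integer $n\geq1$.

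Suppose that $f$ contributes to $F_H$ at such a representative. Then the coefficients of $nf$ are integers satisfying $12ae-3bd+c^2=-3An^2$. They obey the upper bounds of Lemma \ref{lem:cusp}, with $H$ replaced by a constant multiple of $H$. Moreover $a\neq0$, since otherwise $y$ would divide $f$. So $F_H(h)$ is bounded independently of $h$ and $H$.

\emph{Step 4: the limit.} For fixed $h$, enlarge the sum defining $F_H(h)$ to all of $V_A(\Q)$ and apply Lemma \ref{lem:circle}. As $\eta$ is $G$-invariant,
\[
\limsup_{H\to\infty}F_H(h)\leq\int_{V_0(\R)}\phi\,|\eta|_\infty\cdot\prod_p\int_{V_A(\Q_p)}\Psi_p\,|\eta|_p.
\]
For $p>z$, the quadric $V_A$ is smooth over $\Z_p$ and has $p^4\pm p^2$ points over $\F_p$, so the factor at $p$ is $1\pm p^{-2}$. The other factors are given by Lemmas \ref{lem:padic} and \ref{lem:real}.

By Step 3 and the finiteness of the volume in \eqref{eq:tamagawa}, the reverse Fatou lemma applies to \eqref{eq:unfold}. It yields
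\begin{multline*}
\limsup_{X\to\infty}\frac1X\sum_{t\in\cT(X)}N(t)\\
\leq2\zeta(2)\cdot\frac32\int_\R w(t)\,dt\cdot\prod_{p\leq z}|3/2|_p(1-p^{-2})\,m_p\vol(U_p)\cdot\prod_{p>z}(1+p^{-2}).
\end{multline*}
We have $\frac32\prod_{p\leq z}|3/2|_p=1$, and $m_p=1$ for $p\notin S$. Let $z\to\infty$, and let $\int_\R w(t)\,dt$ decrease to $1$. The right-hand side tends to $2\mu\prod_{p\in S}m_p$.
\end{proof}

\end{document}
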